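# A universal bound on common stabilizations of bridge spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two bridge spheres of a knot in $S^3$, with $p$ and $q$ bridges, have a common stabilization with at most $23pq$ bridges. The bound does not depend on the knot. It makes Birman's stable equivalence theorem for plats effective. It also implies that isotopic knots of total curvature at most $\kappa$ are isotopic through knots of total curvature $O(\kappa^2)$.

## 1. Introduction

A *$p$-bridge sphere* for a link $L\subset S^3$ cuts $(S^3,L)$ into two trivial $p$-string tangles, labelled upper and lower. We consider bridge spheres up to ambient isotopy preserving $L$ and the labels. A *stabilization* (or perturbation) adds a cancelling maximum and minimum. Up to isotopy it depends only on the component of $L$ on which it is performed.

Any two bridge spheres have a common stabilization, by Birman [Bi] and Hayashi [Ha]. The *stabilization problem* asks how many bridges this requires. The following was known.

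* **Special knots.** Every non-minimal bridge sphere is stabilized for the unknot and 2-bridge knots (Otal [Ot1, Ot2]), torus knots (Ozawa [Oz1]), and certain cables (Zupan [Zu]).
* **Failure in general.** Ozawa [Oz1] asked whether this holds for all knots. It does not (Ozawa–Takao [OT]). A single knot can even have unstabilized bridge spheres with arbitrarily many bridges (Jang–Kobayashi–Ozawa–Takao [JKOT]).
* **Lower bounds.** Johnson and Tomova [JT] showed that exchanging the sides of an $n$-bridge sphere can require $2n$ bridges. They also found spheres with $2n$ and $2n-1$ bridges whose common stabilizations have at least $3n-4$.
* **Heegaard splittings.** The analogous problem has linear upper bounds, due to Rubinstein–Scharlemann [RS] for non-Haken manifolds and to Johnson [Jo] in general. These do not apply to bridge spheres, since a common stabilization in the double branched cover need not be equivariant.

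To my knowledge, no upper bound in terms of the two bridge numbers alone was known. We prove one.

**Theorem 1.** *Let $S$ and $S'$ be bridge spheres, with $p$ and $q$ bridges, for a knot or non-split link $L\subset S^3$. Then $S$ can be changed into $S'$ by isotopies, stabilizations and destabilizations, through bridge spheres with at most $23pq$ bridges.*

*In particular, if $L$ is a knot, then $S$ and $S'$ have a common stabilization with at most $23pq$ bridges.*

The second statement follows from the first. For a knot, all spheres in such a sequence have the same stabilization with $23pq$ bridges.

Taking $S'$ minimal gives a quantitative answer to Ozawa's question. Any $p$-bridge sphere of a knot $K$ destabilizes to any minimal one after being stabilized to $23\,b(K)\,p$ bridges.

Let $H_{2n}$ be the Hilden subgroup of the braid group $B_{2n}$. It consists of the braids whose action on the $2n$-punctured sphere extends over the standard trivial tangle.

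**Corollary 2.** *Suppose the plat closures of $\beta\in B_{2p}$ and $\beta'\in B_{2q}$ are knots, and let $M=23pq$. These knots are isotopic if and only if the stabilizations of $\beta$ and $\beta'$ to $B_{2M}$ lie in the same double coset of $H_{2M}$.*

**Corollary 3.** *There is an absolute constant $C$ such that any two isotopic smooth knots in $\mathbb R^3$ of total curvature at most $\kappa$ are isotopic through knots of total curvature at most $C\kappa^2$.*

I do not know whether $23pq$ can be replaced by a linear function of $p+q$.

**Outline.** We work with *skeletons*: systems of spheres that cut $L$ into planar tangles. A skeleton determines a bridge sphere. Its bridge number is controlled by how often $L$ doubles back, however many spheres the skeleton has (§2).

We replace $S'$ by a thinned skeleton $\mathcal F$ (§3), and $S$ by a skeleton $\Sigma$ of level spheres. We then surger $\Sigma$ along discs of $\mathcal F$, as in Hatcher's surgery of sphere systems [Ht]. Two new ingredients control this process. A mirror symmetry in each piece survives every surgery, so the pieces stay planar (§4). A counting argument bounds the doubling back independently of the number of surgeries (§§5–6).

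## 2. Skeletons

Throughout, $L$ is non-split, and surfaces other than mirrors (defined below) are transverse to $L$. The points of $D\cap L$ are the *punctures* of a surface $D$, and $|D|$ is their number. A set is *clean* if it misses $L$. A *compressing disc* for a sphere $F$ is a clean disc whose boundary has punctures of $F$ on both sides.

Fix a ball $B_0$ meeting $L$ in one unknotted arc, and let $\sigma_0=\partial B_0$. A *sphere system* $\Sigma$ is a finite set of disjoint spheres in $S^3-\operatorname{int}B_0$ that includes $\sigma_0$. Its *pieces* are the closures of its complementary regions, other than $B_0$.

The boundary sphere of a piece $P$ that faces $B_0$ is its *root*. Its other boundary spheres are *inner*. Collapsing each complementary ball of $P$ to a vertex turns $L$ into a graph $\Gamma(P)\subset S^3$. An arc of $L\cap P$ with both ends on the same sphere is a *loop*. Let $\ell(\Sigma)$ be the total number of loops in all pieces.

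### Amalgamation

A piece $C$ is *trivial* with respect to a boundary sphere $\partial_+C$ if disjoint clean discs with boundary on $\partial_+C$ cut it into:

* products $\sigma\times I$ meeting $L$ in vertical arcs, one for each sphere $\sigma$ of $\partial_-C=\partial C-\partial_+C$; and
* balls that each contain one unknotted arc, called a *bridge*.

We use three standard facts. The spheres of $\partial_-C$ have no compressing discs in $C$. A compressing disc for $\partial_+C$ cuts $C$ into two trivial pieces. Gluing $\partial_+C$ to a sphere of $\partial_-C'$, where $C'$ is trivial, gives a trivial piece.

Suppose all boundary spheres of a piece $P$ meet $L$. A *bridge sphere for $P$* is a sphere $H\subset\operatorname{int}P$ that separates the root from the inner spheres and cuts $P$ into two parts, both trivial with respect to $H$. The part containing the root is the *lower* part.

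The lower part is a regular neighbourhood of the root together with a *comb*: disjoint arcs, called *teeth*, one from the root to each lower bridge. The comb is unique up to isotopy and edge slides. When $P=S^3-\operatorname{int}B_0$, a bridge sphere with $t$ teeth is a $(t+1)$-bridge sphere for $L$.

Let $P$ and $P'$ have bridge spheres $H$ and $H'$, and suppose the root $\sigma$ of $P'$ is an inner sphere of $P$. Extend the teeth of $H'$ vertically through the product $\sigma\times I$ in the upper part $C$ of $H$. Add a neighbourhood of the extended teeth to the lower part of $H$. The resulting sphere is the *amalgamation* of $H$ and $H'$. This is the bridge version of Schultens' construction [Sc], and it has the usual properties (compare [La]).

**Lemma 2.1.** *The amalgamation is a bridge sphere for $P\cup P'$, and numbers of teeth add. Its isotopy class depends only on those of $H$ and $H'$. Repeated amalgamation is independent of order. Stabilizing $H$ or $H'$ stabilizes the amalgamation.*

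*Proof.* The new upper part is the upper part of $H'$, thickened by a collar, with the rest of $C$ attached by clean 1-handles. So it is trivial.

The vertical extension is unique up to isotopy fixing $\sigma$. Indeed, outermost-arc surgery joins any two disc systems for $C$ by a sequence in which consecutive systems are disjoint. Disjoint systems cut off isotopic products. Finally, the product structure is unique up to isotopy fixing $\sigma$ [Wa, Lemma 3.5]. Isotopies and edge slides of the comb of $H'$ extend vertically, so the amalgamation is well defined.

Vertical arcs in the new upper part are obtained by concatenating vertical arcs. Hence every order of amalgamation gives the sphere obtained by extending all teeth, piece by piece, down to the root.

A stabilization adds either a tooth parallel to an existing tooth, or a short tooth beside an arc of $L$ ending on the root. After extension, and after sliding its tip along $L$, such a tooth is again of one of these two kinds. ∎

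### Planar pieces

A *reflection* of a piece $P$ is an involution whose fixed set, the *mirror*, is a connected planar surface meeting each boundary sphere in one circle. Call $P$ *planar* if it has a reflection whose mirror contains $L\cap P$.

A piece assembled from products and one-arc balls by clean 1-handles is planar: choose mirrors that run through the attaching discs. In particular, trivial pieces are planar.

Suppose $P$ is planar and all its boundary spheres meet $L$. Then $\Gamma=\Gamma(P)$ lies in a 2-sphere $\Pi\subset S^3$. It is connected, since otherwise a circle in $\Pi$ would give a splitting sphere for $L$.

The next lemma refines Ozawa's extension of Otal's theorem to planar graphs [Oz2, Theorem 1.1]. We give a proof modelled on Jaco's proof of Haken's lemma [Ja].

**Lemma 2.2.** *Such a piece $P$ has a* standard *bridge sphere, from which every bridge sphere for $P$ is obtained by zero or more stabilizations. It has one tooth for each arc of $L\cap P$ with neither end on the root.*

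*Proof.* Let $H$ be a bridge sphere for $P$. We first isotope $H$ to meet $\Pi$ in one circle.

After shrinking the lower part onto its comb, $\Pi$ meets one side of $H$ in discs. Among all positions in which $\Pi$ meets one side or the other in discs, minimize the number $d$ of discs. Suppose $d\ge2$. The part $Q$ of $\Pi$ in the other side $W$ is a connected planar surface with $d$ boundary circles.

All compressions and boundary compressions of $Q$ below are along discs missing $\Gamma$. There is no compression along a curve essential in $Q$. As $\Gamma$ is connected, such a curve would bound a disc in $\Pi-\Gamma$, and exchanging the two discs would be an isotopy lowering $d$. This incompressibility persists under boundary compression.

*Some sequence of boundary compressions turns $Q$ into discs.* The components of $\Gamma\cap W$ are arcs and stars. Take a bridge disc for each arc. For each star with $k$ legs, take a chain of $k-1$ vertical discs between consecutive legs. These discs cut the exterior of $\Gamma$ in $W$ into a ball. After untwisting along the arcs and legs, they lie on one side of $\Pi$ near $\Gamma$.

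Remove their circles of intersection with $Q$ by incompressibility. Remove the arcs of intersection outside $\Gamma$ by boundary compressing along outermost ones. The discs belonging to one component of $\Gamma\cap W$ have a neighbourhood whose frontier is a disc. Remove its arcs of intersection with $Q$ in the same way. This splits off from $Q$ a disc around each component of $\Gamma\cap W$. The rest is incompressible in a ball, so it consists of discs.

*Only arcs essential in the current surface are needed.* Suppose a boundary compression splits off a disc $\Lambda$. The previous surface is recovered by attaching a band lying in $H$. A subsequent boundary compressing disc along an essential arc can be moved off this band: slide the intersections along the band and over a parallel copy of $\Lambda$, which misses $\Gamma$. It then serves for the previous surface. By induction, an essential boundary compression exists as long as some component is not a disc.

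Cutting $Q$ successively along essential arcs ends with at most $d-1$ discs. Indeed, each disc comes from cutting an annulus, which lowers the first Betti number, initially $d-1$. Boundary compressions are realized by isotopies of $H$, so this contradicts minimality. Thus $d=1$.

Now regard one ball bounded by $\Pi$ as a cone with apex the root vertex. For a finite set $X$ of points on the edges of $\Gamma$, let $H(X)$ be the boundary of a neighbourhood of the root vertex together with the cone on $X$. By the Alexander trick, its isotopy class does not depend on the cone structure.

Since $H\cap\Pi$ is one circle, we can choose the cone structure so that the lower side of $H$ meets this ball in a subcone. Then $H=H(X)$, where $X$ has one point on each lower bridge.

Every edge not incident to the root contains a point of $X$. Let $X_0\subset X$ consist of one point on each such edge. Cutting $\Gamma$ at $X_0$ and at the root leaves stars and arcs, and the cones on these show that $H(X_0)$ is a bridge sphere.

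Each point of $X-X_0$ lies on an edge that already has a tooth, or on an edge incident to the root. So it contributes a stabilization. The isotopy class of $H(X_0)$ does not depend on $H$. ∎

A *skeleton* is a sphere system whose pieces are all planar. To define its bridge sphere $S(\Sigma)$, first discard any clean spheres. They bound clean balls, so this preserves planarity. Then amalgamate the standard bridge spheres of the pieces.

Write $\Sigma\sim_M\Sigma'$ if the two skeletons are joined by a sequence of skeletons with $\ell\le M$, where consecutive terms are isotopic or one contains the other.

**Proposition 2.3.** *If $\Sigma\sim_M\Sigma'$, then $S(\Sigma)$ and $S(\Sigma')$ are joined by isotopies, stabilizations and destabilizations through spheres with at most $M$ bridges.*

*Proof.* Follow $L$ through the tree dual to $\Sigma$, and record the distance from $B_0$. Local maxima are the arcs with both ends on the root of their piece. Local minima are the arc in $B_0$ and the arcs with neither end on the root. The bridge number of $S(\Sigma)$ is the number of minima. This equals the number of maxima, which is at most $\ell(\Sigma)$.

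Suppose $\Sigma_1\subset\Sigma_2$ are skeletons. Form $S(\Sigma_2)$ by first amalgamating within each piece of $\Sigma_1$. By Lemma 2.2, this gives a stabilization of the standard sphere of that piece. By Lemma 2.1, $S(\Sigma_2)$ is obtained from $S(\Sigma_1)$ by stabilizations. ∎

We now set up Theorem 1, assuming $p\ge q$. Choose a height function $h$ on $S^3$, with two critical points, that puts $L$ in $p$-bridge position with $S$ as a level sphere. Give the critical points of $h|_L$ distinct heights. Let $B_0$ be a sublevel set containing only the lowest of them. Isotope $S'$ so that $B_0$ is a small ball on one of its lower bridges.

If $q=1$, the complement of $B_0$ is planar, and Lemma 2.2 shows that $S$ is obtained from $S'$ by stabilizations. So assume $q\ge2$. The skeletons $\{\sigma_0,S\}$ and $\{\sigma_0,S'\}$ have bridge spheres $S$ and $S'$. It suffices to prove
$$\{\sigma_0,S\}\sim_{23pq}\{\sigma_0,S'\}.$$

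## 3. Preparing the second sphere

We use the untelescoping of Hayashi and Shimokawa [HS], keeping track of skeletons.

**Lemma 3.1.** *There is a skeleton $\mathcal F\sim_{2q-1}\{\sigma_0,S'\}$, with spheres labelled thick or thin, such that:*

1. *every piece $C$ is trivial, with $\partial_+C$ thick and $\partial_-C$ thin;*
2. *every sphere has between $2$ and $2q$ punctures;*
3. *there are at most $q-1$ thick spheres;*
4. *each thick sphere has compressing discs in both adjacent pieces, and any two on opposite sides intersect.*

*Proof.* Start with $S'$ thick and $\sigma_0$ thin. We use two moves.

Suppose a thick sphere $F$ has disjoint compressing discs $D_1,D_2$ in its two adjacent pieces $C_1,C_2$. Their boundaries cut $F$ into discs $a_1,a_2$, with $\partial a_i=\partial D_i$, and an annulus $m$. Each of these three has at least two punctures, by parity and because $L$ is non-split.

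Let $F_1\subset C_1$ be a push-off of $D_1\cup m\cup a_2$. Let $F_2\subset C_2$ be a push-off of $D_2\cup m\cup a_1$. Let $G=D_1\cup m\cup D_2$. Add $F_1$ and $F_2$ as thick spheres, then delete $F$, then add $G$ as a thin sphere.

The region between $F_1$ and $F_2$ is $G\times I$ with a trivial piece attached to each end by a clean 1-handle. So all three steps give skeletons, and (1) holds at the end. Each $F_i$ has at least four punctures, and fewer than $F$.

Suppose instead that a piece is a product. Its thin boundary has at least four punctures, so it is not $\sigma_0$. Delete both of its boundary spheres. This preserves (1).

Both moves decrease the multiset of puncture numbers of the thick spheres, so the process stops. At every step the loops correspond to the original $2q-1$ bridges outside $B_0$.

At the end no piece is a product or a one-arc ball, so (4) holds. Suppose there are $t$ thick spheres. Then there are $2t$ pieces, and $t-1$ thin spheres besides $\sigma_0$. In each piece, the bridges and the spheres of $\partial_-C$ together number at least two. Summing gives $(2q-1)+(2t-1)\ge4t$, so $t\le q-1$. ∎

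The *special points* of $F\in\mathcal F-\{\sigma_0\}$ are its punctures and the critical points of $h|_F$. In general position they have distinct heights. Removing the level components through them leaves open annuli foliated by level circles, which we call *bands*. A band is *exceptional* if its circles bound compressing discs in an adjacent piece of $\mathcal F$.

The *special heights* are the heights of all special points of these spheres and of the critical points of $h|_L$. The next lemma is a sweepout argument in the style of [RS].

**Lemma 3.2.** *After an isotopy, $\mathcal F$ is in general position, with distinct special heights, and has at most $q-1$ exceptional bands. Each runs between two consecutive special heights.*

*Proof.* Thin spheres have no exceptional bands. Let $F$ be thick, with adjacent pieces $C_1,C_2$. An ambient isotopy supported inside $C_1\cup C_2$ makes a compressing disc in $C_1$ small and level, producing an exceptional band for $C_1$. Another does the same for $C_2$. Join these two positions by a generic isotopy $F_s$.

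By Lemma 3.1(4), no $F_s$ has exceptional bands for both sides. So there is a parameter $s_0$ at which the exceptional bands for $C_1$ disappear.

There are two kinds of degenerate parameter. A birth or death of critical points does not change the set of isotopy classes of essential level circles. When two special points exchange heights, every band persists except possibly one band joining their level components, whose height shrinks to zero.

Hence just before $s_0$ there is exactly one exceptional band, and its height is as small as we like.

The regions $C_1\cup C_2$ of different thick spheres have disjoint interiors, so we may do this for all of them at once. Choose the isotopies generically, so that the only coincidences of special heights in the limit positions are the one on each thick sphere. Stop sufficiently close to these limits. ∎

Fix this position of $\mathcal F$.

## 4. Symmetric position

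We consider sphere systems $\Sigma$ whose spheres either belong to $\mathcal F$ or are transverse to it, with intersections missing $L$. A *circle* will mean a component of a transverse intersection. The circles cut the spheres of $\mathcal F-\Sigma$ into *patches*.

A piece $P$ of $\Sigma$ is *symmetric* if it has a reflection such that:

* the mirror contains $L\cap P$;
* the union of the patches in $P$ is invariant;
* the mirror is transverse to these patches and meets every circle in $\partial P$.

Each circle and each patch in $P$ is then invariant. Reflections of adjacent pieces need not agree. Symmetric pieces are planar.

**Lemma 4.1.** *Let $\Sigma_h$ consist of one level sphere between each two consecutive special heights, the lowest being $\sigma_0$, and one above them all. Then all pieces of $\Sigma_h$ are symmetric, and $\ell(\Sigma_h)=2p-1$.*

*Proof.* The top piece is a ball missing $L$ and $\mathcal F$. Every other piece is a slab in which $L$ and $\mathcal F$ can be taken vertical, except near one point. That point is an extremum of $L$, a puncture of $\mathcal F$, or a centre or saddle of $\mathcal F$. Each of these local models has a vertical plane of symmetry containing $L$. At a saddle, choose the plane passing through both lobes of the figure eight.

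In the level sphere through the point, extend the trace of this plane to a simple closed curve that passes through every puncture and meets every circle, and each lobe, exactly twice. This is possible by induction on the nesting of the circles. There is a reflection of the level sphere in this curve preserving all circles and lobes. Together with the local model, it extends over the slab.

Each critical point of $h|_L$ outside $B_0$ gives one loop, and there are no others. ∎

Suppose a patch $D\subset P$ is a disc, with boundary on $\sigma\in\Sigma$. Let $N$ be a regular neighbourhood of $\sigma\cup D$ in $P$. Its frontier consists of two spheres $\sigma',\sigma''$. *Surgery along $D$* is the two-step move
$$\Sigma\ \subset\ \Sigma^+=\Sigma\cup\{\sigma',\sigma''\}\ \supset\ \Sigma'=\Sigma^+-\{\sigma\}.$$

**Lemma 4.2.** *If both pieces adjacent to $\sigma$ are symmetric, then so are all new pieces of $\Sigma^+$ and $\Sigma'$. Moreover $\ell(\Sigma^+)\le\ell(\Sigma)+2|D|$. If $D$ is clean, then $\ell(\Sigma')\le\ell(\Sigma)$.*

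*Proof.* The invariant disc $D$ meets the mirror of $P$ in one arc. Take $N$ invariant. The reflection then restricts to $N$ and to the two components of $P-N$.

Let $\widetilde P$ be the other piece adjacent to $\sigma$. Then $\widetilde P\cup N$ is $\widetilde P$ with a collar and a 2-handle $D\times I$ attached along the invariant circle $\partial D$. Join the two fixed points on this circle by an arc in $D$ through all the punctures of $D$. Reflection in this arc extends the reflection of $\widetilde P$ over the 2-handle.

The piece $N$ contains no loops. At most $2|D|$ arcs in $P-N$ have an end on a copy of $D$. Any other arc is a loop only if it was one before. This gives both inequalities. ∎

A *fold* is a patch $Q$ that is a clean annulus with both ends on the same sphere $\sigma\in\Sigma$. Let $A(Q)\subset\sigma$ be the annulus between its ends. The fold cuts one of the balls bounded by $\sigma$ into two regions. Let $R(Q)$ be the one bounded by $Q\cup A(Q)$.

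**Lemma 4.3.** *There is a skeleton $\Sigma\sim_{2p-1}\{\sigma_0,S\}$, sharing only $\sigma_0$ with $\mathcal F$, with symmetric pieces and no clean spheres. It carries a set of* marks*, consisting of its punctures and at most $q-1$ extra points, such that:*

*(a) every circle has punctures on both sides in its sphere of $\mathcal F$;*

*(b) every circle has marks on both sides in its sphere of $\Sigma$;*

*(c) for every fold $Q$, the annulus $A(Q)$ contains a mark.*

*Proof.* Start with $\Sigma_h$, which contains a sphere isotopic to $S$. By Lemma 3.2, at most $q-1$ of its circles lie in exceptional bands, and these lie on different level spheres. Call them exceptional circles.

Surger along clean disc patches until none remain. By Lemma 4.2, the pieces stay symmetric and $\ell\le2p-1$ throughout. Now (a) holds.

If a circle bounds a clean innermost disc in a sphere of $\Sigma$, then by (a) this is a compressing disc in a piece of $\mathcal F$. So the circle is exceptional.

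Each sphere of $\Sigma$ carries at most one exceptional circle. If a clean sphere carried any circles, it would therefore carry exactly one, and its two discs would contradict Lemma 3.1(4). So the clean spheres, and the clean balls they bound, miss $\mathcal F$. Discard them. Put an extra mark in each remaining clean innermost disc. Now (b) holds.

Suppose $Q\subset P$ is a fold with ends on $\sigma$, and $A(Q)$ has no marks. Since $\Gamma(P)$ is connected, $R(Q)$ is clean and contains no other sphere of $\Sigma$. The mirror meets $R(Q)$ in two discs, each bounded by a spanning arc of $Q$ and a spanning arc of $A(Q)$. They cut $R(Q)$ into two balls. Hence $Q$ is parallel to $A(Q)$ across $R(Q)$.

Isotope $\sigma$ across $R(Q)$ and slightly beyond $Q$. This lowers the number of circles and preserves (a) and (b). The piece $P$ loses an invariant region, so it stays symmetric.

The piece on the other side of $\sigma$ gains $R(Q)$, with the patches in it, glued along $A(Q)$. By (b), all circles in $A(Q)$ are parallel to its core. The two reflections of $A(Q)$ can therefore be matched by an isotopy preserving these circles. So this piece also stays symmetric.

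Repeat until (c) holds. ∎

## 5. Counting folds

Fix $\Sigma$ as in Lemma 4.3. We have no bound on its number of folds, because many may be parallel. Call a set of folds *independent* if no end of one separates the two ends of another on a sphere of $\Sigma$.

**Lemma 5.1.** *An independent set contains at most $8(p+q-2)$ folds.*

*Proof.* Let $\sigma$ be a boundary sphere of a piece $P$. Partition the marks on $\sigma$ into *blocks*. Two punctures are in the same block if their arcs in $P$ lie in the same component of $\Gamma(P)$ minus the vertex $\sigma$. Each extra mark is a block by itself. Let $n(P,\sigma)$ be the number of blocks.

We first show that
$$\sum_{(P,\sigma)}\bigl(n(P,\sigma)-1\bigr)\le 2(p+q-2).\tag{1}$$

Ignore the extra marks for the moment. Suppose the connected graph $\Gamma(P)$ has $v_P$ vertices and $\ell_P$ loops, and choose a spanning tree. The number of blocks at a vertex is at most its number of loops plus its degree in the tree. So $P$ contributes at most $\ell_P+v_P-2$ to the sum.

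If $\Sigma$ has $s$ spheres, then it has $s$ pieces and $\sum v_P=2s-1$. The total is therefore at most $\ell(\Sigma)-1\le2p-2$. Each extra mark adds $2$, which proves (1).

Now fix $(P,\sigma)$, write $n=n(P,\sigma)$, and consider the folds of the independent set that lie in $P$ with ends on $\sigma$. A fold $Q$ misses $\Gamma(P)$, so each block lies entirely inside or entirely outside $A(Q)$. Let $Z(Q)$ be the set of blocks inside. It is nonempty by (c) and proper by (b).

Two folds $Q,Q'$ are disjoint separating surfaces in a ball. So some side of $Q$ is disjoint from some side of $Q'$. Thus the bipartitions of the blocks given by the sets $Z(Q)$ are pairwise non-crossing.

For $n\ge2$, a non-crossing family of bipartitions of an $n$-element set has at most $2n-3$ members, the maximal number of edges of a tree with $n$ leaves and no vertices of degree two. So there are at most $4(n-1)$ different sets $Z(Q)$. This also holds when $n=1$.

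Finally, suppose $Z(Q)=Z(Q')$ with $Q\ne Q'$. Since this set is nonempty and proper, the regions $R(Q)$ and $R(Q')$ are nested. Say $A(Q')\subset A(Q)$. There are no marks in $A(Q)-A(Q')$.

By (b), each disc of $\sigma-A(Q')$ contains a mark, and therefore contains a disc of $\sigma-A(Q)$. Then the ends of $Q'$ separate the ends of $Q$, contradicting independence.

So $(P,\sigma)$ accounts for at most $4(n-1)$ folds. Summing and using (1) proves the lemma. ∎

## 6. Proof of Theorem 1

The patches of a sphere $F\in\mathcal F-\{\sigma_0\}$ are the vertices of a tree whose edges are the circles. Since $|F|\le2q$, there is a *central* patch whose complementary discs each have at most $q$ punctures. For a circle $c\subset F$, let $D_c\subset F$ be the disc bounded by $c$ that does not contain the central patch. By (a),
$$1\le|D_c|\le q.$$

Let $\mathcal C$ be a set of circles that contains, with each $c$, all circles in $D_c$. Let $\Sigma(\mathcal C)$ be the result of surgering along the discs $D_c$ for $c\in\mathcal C$, innermost first. Its spheres are the components of $\Sigma$ cut along $\mathcal C$, capped off by parallel copies of these discs.

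### The sequence of skeletons

Order the pieces $X_1,\dots,X_r$ of $\mathcal F$ so that each union $U_j=B_0\cup X_1\cup\dots\cup X_j$ is connected. Put $U_0=B_0$.

At the start of stage $j$, the current skeleton agrees with $\mathcal F$ on $U_{j-1}$. Outside $U_{j-1}$ it agrees with $\Sigma(\mathcal C)$, where $\mathcal C$ is the set of circles lying in $U_{j-1}$. Its pieces outside $U_{j-1}$ are symmetric. Stage 1 starts with $\Sigma$. Stage $j$ has three steps.

1. Surger along $D_c$ for all circles $c$ on the inner spheres of $X_j$, one at a time and innermost first. Add each such $c$ to $\mathcal C$.
2. Add the inner spheres of $X_j$ to the skeleton.
3. Delete all spheres in the interior of $X_j$.

Step 1 preserves symmetry by Lemma 4.2. After it, each inner sphere of $X_j$ lies inside a symmetric piece. It is invariant and meets the mirror in one circle, so step 2 also preserves symmetry. Step 3 gives a skeleton because $X_j$ is planar.

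Thus all these systems are skeletons, and the last is $\mathcal F$.

### Bounding the number of loops

Consider a skeleton occurring in stage $j$ before step 3, other than the intermediate system $\Sigma^+$ of a surgery. It has at most $2q-1$ loops inside $U_{j-1}$. We count those outside.

Call the punctures on $\partial U_{j-1}\cup\partial X_j$ *active*. These lie on $\partial U_j$ or on the root of $X_j$. Each arc of $L$ outside $U_j$ starts and ends on the same sphere, so it contains a loop of $\mathcal F$. Hence $|\partial U_j|\le2(2q-1)$. The root of $X_j$ has at most $2q$ punctures, so there are at most $6q$ active punctures.

Outside $U_{j-1}$, the link meets the skeleton in points of $L\cap\Sigma$ and in a *cluster* near each active puncture $x\in F$. On each side of $F$, the cluster has one point for each $c\in\mathcal C$ with $x\in D_c$. These points are ordered by inclusion of the discs, with the largest disc nearest $x$. The cluster also contains $x$ if $F$ belongs to the skeleton.

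Every arc of $L$ in a piece outside $U_{j-1}$ is of one of four kinds.

**(i) Arcs with no end in a cluster.** These are arcs of the original skeleton $\Sigma$. Surgery only splits spheres, so such an arc is a loop only if it was one originally. They give at most $2p-1$ loops.

**(ii) Arcs leaving a cluster at one of its two extremities.** There are at most $12q$ of these.

**(iii) Arcs within a cluster that contain $x$ or end at $x$.** These are not loops. The two copies of a disc $D_c$ lie on different spheres, because $c$ separates its sphere of $\Sigma$, and neither of these spheres is $F$.

**(iv) Arcs between consecutive copies of discs $D_c\subset D_{c'}$ on the same side of $F$.** Here $c$ and $c'$ are boundary circles of one original patch $Q$.

Such an arc is a loop only if $c$ and $c'$ lie on the same sphere $\sigma\in\Sigma$, and both copies cap off the same component of $\sigma$ cut along $\mathcal C$. In that case no circle of $\mathcal C$ separates $c$ from $c'$ on $\sigma$. This component lies on the side of $c$ facing $c'$, which determines the side of $F$. So each pair $(x,Q)$ gives at most one loop. There are two cases.

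* *The patch $Q$ is not a clean annulus.* Then it has a puncture or a third boundary circle, so $|D_{c'}|>|D_c|$. For a given $x$ this happens at most $q-1$ times. These patches give at most $6q(q-1)$ loops.
* *The patch $Q$ is a clean annulus.* If it gives a loop, it is a fold whose ends belong to $\mathcal C$ and are separated by no circle of $\mathcal C$. The set of all such folds is independent. Each gives at most $|D_c|\le q$ loops. By Lemma 5.1, they give at most $8q(p+q-2)$ loops.

By Lemma 4.2, the intermediate systems $\Sigma^+$ have at most $2q$ further loops. So every skeleton in the sequence satisfies
$$
\begin{aligned}
\ell&\le(2q-1)+(2p-1)+12q+6q(q-1)+8q(p+q-2)+2q\\
&=8pq+14q^2+2p-6q-2\\
&\le 23pq,
\end{aligned}
$$
using $p\ge q\ge2$. Together with Lemmas 4.3 and 3.1, this gives
$$\{\sigma_0,S\}\ \sim_{2p-1}\ \Sigma\ \sim_{23pq}\ \mathcal F\ \sim_{2q-1}\ \{\sigma_0,S'\}.$$
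Proposition 2.3 completes the proof. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Suppose the knots are isotopic. By Theorem 1, an orientation-preserving diffeomorphism of $S^3$ carries one stabilized plat to the other, and the upper ball to the upper ball.

Its restrictions to the two balls show that the two braids, viewed as mapping classes of the punctured sphere, differ by multiplication on the left and right by classes that extend over the trivial tangle. The map from $B_{2M}$ to this mapping class group is onto, and its kernel lies in $H_{2M}$. So the braids lie in the same double coset. The converse is immediate. ∎

*Proof of Corollary 3.* For a knot $K$ and a unit vector $u$, let $N_K(u)$ be the number of local maxima of $x\mapsto u\cdot x$ on $K$. By Milnor [Mi], the total curvature of $K$ is $2\pi$ times the average of $N_K$ over the unit sphere.

Fix a unit vector $v$. For $0<\varepsilon\le1$, let $A_\varepsilon$ fix $v$ and multiply $v^\perp$ by $\varepsilon$. The total curvature of $A_\varepsilon K$ is $2\pi$ times the average of $N_K$ against the probability density
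$$\varepsilon^{-2}\left(\cos^2\theta+\varepsilon^{-2}\sin^2\theta\right)^{-3/2},$$
where $\theta$ is the angle from $v$. This density decreases away from $\pm v$, and $N_K$ is even. So the average is at most the Hardy–Littlewood maximal function of $N_K$ at $v$.

By the weak type $(1,1)$ inequality, we can choose a generic $v$ at which this maximal function is at most $C_0\kappa$, with $C_0$ absolute. Then every $A_\varepsilon K$ has total curvature at most $2\pi C_0\kappa$, and $N_K(v)\le C_0\kappa$. Do this for both knots $K_0,K_1$, and rotate them so that both directions $v$ are vertical.

Each knot can be isotoped to a plat without adding maxima. Plats in the same Hilden double coset are isotopic through bridge positions [Ho]. So Corollary 2 gives an isotopy $K_t$ with at most $M=23(C_0\kappa)^2$ maxima, whose height function degenerates only at finitely many births and deaths.

By compactness, $N_{K_t}\le M+1$ on a fixed neighbourhood of $\pm v$, and the integrals of the $N_{K_t}$ are uniformly bounded. Outside this neighbourhood the density tends uniformly to zero as $\varepsilon\to0$. Hence, for small $\varepsilon$, every $A_\varepsilon K_t$ has total curvature at most $2\pi(M+2)$.

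Now squeeze $K_0$ to $A_\varepsilon K_0$, follow $A_\varepsilon K_t$, and unsqueeze to $K_1$. Since $\kappa\ge2\pi$, all curves in this isotopy have total curvature at most $C\kappa^2$ for an absolute constant $C$. ∎
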